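\documentclass[12pt,oneside,a4paper]{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

\newcommand{\IC}{{\bf C}}
\newcommand{\IR}{{\bf R}}
\newcommand{\IQ}{{\bf Q}}
\newcommand{\IZ}{{\bf Z}}
\newcommand{\IA}{{\bf A}}
\newcommand{\IQbar}{\overline{\bf Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Torsion Points on Vector Extensions of Products of Elliptic Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the relative Manin-Mumford Conjecture for extensions of a product of elliptic schemes by a vector group. The base, the subvariety, and the vector group may have any dimension, and all may be defined over $\IC$. No height bound for the torsion points is known in this generality. In its place we show that the degree of a torsion point on an elliptic curve grows at least like a fixed power of its order, uniformly in the curve.
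\end{abstract}
\maketitle

\section{Main Result}

Hindry \cite{Hindry} proved that an irreducible subvariety of a complex commutative algebraic group with a Zariski dense set of torsion points is a torsion coset. Now let the group move in a family. The relative Manin-Mumford Conjecture, which goes back to Pink \cite{Pink} and to Masser and Zannier \cite{MZ}, predicts that a subvariety with dense torsion points has dimension at least that of the fibers, unless there is a group theoretic reason to the contrary.

For abelian schemes this is a theorem of Gao and Habegger \cite{GH}. Products of elliptic schemes over $\IQbar$ were treated earlier by K\"uhne \cite{Kuehne}. In extensions by tori, Bertrand \cite{Bertrand} found counterexamples, the Ribet sections. A statement that allows for them was proved for curves in families of surfaces by Bertrand, Masser, Pillay, and Zannier \cite{BMPZ}, and in general in a recent preprint of Nguyen-Dang \cite{ND}.

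Less is known about extensions by vector groups. They appear in the study of Pell's equation in polynomials and of integration in elementary terms \cite{MZActa}. Schmidt \cite{Schmidt} settled the case of a curve in an extension of an elliptic scheme by ${\bf G}_a$. Our main result covers any number of elliptic factors, any vector group, and subvarieties of any dimension.

Varieties are defined over $\IC$ unless we say otherwise. A point of a group scheme is called torsion if it has finite order in its fiber.

\begin{theorem}\label{thm:main}
Let $S$ be an irreducible variety and let $\cA\to S$ be an abelian scheme whose geometric generic fiber is isogenous to a product of elliptic curves. Let $\cG\to S$ be a commutative extension of $\cA$ by a vector bundle. Let $X\subset\cG$ be an irreducible subvariety that dominates $S$. Suppose that no irreducible component of the geometric generic fiber of $X$ lies in a proper algebraic subgroup of the geometric generic fiber of $\cG$. If the torsion points of $X$ are Zariski dense in $X$, then
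\[
\dim X\ge \dim\cG-\dim S.
\]
\end{theorem}

The elliptic curves may be constant, isogenous to one another, or unrelated.

Here is an application. Let $\zeta$ be the Weierstrass zeta function of the lattice $\IZ+\IZ\tau$ and let $\eta_1,\eta_2$ be its quasi-periods. For $(r,s)\in\IQ^2\smallsetminus\frac12\IZ^2$, Hecke's Eisenstein series
\[
Z_{r,s}(\tau)=\zeta(r+s\tau)-r\eta_1-s\eta_2
\]
is a non-zero modular form of weight one. Let $\Sigma$ be the set of all $j(\tau)$ such that $\tau$ is a zero of some $Z_{r,s}$. By Hermite's solution of Lam\'e's equation, these are the $j$-invariants of the curves on which $y''=(2\wp+B)y$ has finite monodromy for some $B$.

\begin{theorem}\label{thm:lame}
Let $V\subsetneq\IA^n$ be an irreducible closed subvariety on which no coordinate is constant and no two coordinates satisfy a modular relation. Then $V\cap\Sigma^n$ is not Zariski dense in $V$.
\end{theorem}

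Let us locate the difficulty in Theorem \ref{thm:main}. Say $\cA$ has relative dimension $g$. Projecting to $\cA$ and applying \cite{GH} gives $\dim X\ge g$, whereas for the universal vector extension we claim $\dim X\ge 2g$. The strategy of Pila and Zannier \cite{PZ} requires a torsion point of order $N$ to have at least a power of $N$ many conjugates. One usually gets this from a bound for the height of the fiber, and the height bound used in \cite{GH} is not available once $\dim X>g$. The torsion bounds of Merel \cite{Merel} and Parent \cite{Parent1} do not involve the height, but they yield only about $\log N$ conjugates for prime $N$.

The proof has two parts. In Section \ref{sec:degree} we establish a polynomial lower bound that is free of the height. We have not found such a bound in the literature, and we do not try to optimize its exponent. Work of David \cite{David} and of Hindry and Silverman \cite{HS} shows that a torsion point of very small degree gives a point of large height on a modular curve $X_0(N)$. Such a point turns out to be almost orthogonal, for the N\'eron-Tate pairing, to its conjugates and to their Hecke translates of small degree. We show that this contradicts the finiteness theorem of Kolyvagin and Logachev. Comparing heights on a modular curve and on its Jacobian goes back to Manin \cite{Manin}, and the one-sided estimate for the pairing to Mumford \cite{Mumford}. Parent \cite{Parent2} combined such ideas with the winding quotient to bound the height of quadratic points on $X_0(p)$. Our additional ingredient is an explicit Hecke operator that kills the rational points of the Jacobian and whose terms of large degree all have the same sign. For these terms Mumford's estimate is enough.

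In Section \ref{sec:betti} we count the rational values of the Betti map, which is holomorphic on the universal vector extension. The theorem of Pila and Wilkie \cite{PW} produces semi-algebraic arcs, and we analyze them with the Ax-Schanuel Theorem of Bakker and Tsimerman \cite{BT}. Both theorems are deduced in Section \ref{sec:proof}.

The first part is specific to elliptic curves. We do not treat vector extensions of general abelian schemes.

\section{The Degree of a Torsion Point}\label{sec:degree}

\begin{proposition}\label{prop:degree}
There is an absolute constant $\delta>0$ with the following property. For every finitely generated field $k\subset\IC$ there is $c(k)>0$ such that, if an elliptic curve over a finite extension $K/k$ has a $K$-rational point of order $N$, then $[K:k]\ge c(k)N^\delta$.
\end{proposition}

In this section $\epsilon>0$ is arbitrarily small, and implied constants depend at most on $\epsilon$. We write $h$ for the absolute logarithmic Weil height.

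\subsection{Local Heights}

Let $E$ be an elliptic curve over a number field $K$ of degree $d$, with invariant $j$. David's Th\'eor\`eme 1.2(i) \cite{David}, in the form recorded in Theorem 3 of \cite{Habegger}, gives
\begin{equation}\label{eq:david}
\#E(K)_{\rm tors}\ll (1+h(j))\,d\log(3d).
\end{equation}
If $j$ is an algebraic integer, then $\#E(K)_{\rm tors}\ll d\log(3d)$ by Hindry and Silverman \cite{HS}. Their method gives a dichotomy for points of prime order.

\begin{lemma}\label{lem:gap}
If $P\in E(K)$ has prime order $p$, then $p\ll d\log (3d)$ or $p^2\ll d\,(h(j)+\log p)$.
\end{lemma}

\begin{proof}
We may suppose that $p$ is large. After an extension of bounded degree, $E$ has good or split multiplicative reduction everywhere. Let $\lambda_v$ be the N\'eron local height and $d_v$ the local degree at a place $v$. If $Q_1,\dots,Q_n$ are distinct multiples of $P$, with $n\ge2$, the sums $\Lambda_v=\sum_{a\ne b}\lambda_v(Q_a-Q_b)$ satisfy $\sum_vd_v\Lambda_v=0$. We use the following standard estimates; see \cite{HS,Petsche}.
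\begin{enumerate}
\item[(i)] We have $\Lambda_v\ge -O(n\log^+|j|_v)$ for finite $v$, and $\Lambda_v\ge-O(n\log^+|j|_v+n\log n)$ for infinite $v$.
\item[(ii)] At a finite place, $\lambda_v\ge0$ on points with non-singular reduction. At a multiplicative place, a point with image $t$ in the component group, regarded as a subgroup of $\IR/\IZ$, has $\lambda_v\ge\frac12B_2(t)\log|j|_v$. Here $B_2$ is the second periodic Bernoulli function.
\item[(iii)] At an infinite place, $\lambda_v\ge\frac1{288}\max\{1,\log|j|_v\}$ on points whose coordinates in a reduced period basis are at most $1/24$ in modulus.
\end{enumerate}

Suppose $P$ has singular reduction at some $v$. Then $p$ divides the order of the component group, so $d_v\log|j|_v\ge p\log2$. Take the $n\ge p/6$ multiples of $P$ with $t\in[0,1/6]$. As $B_2\ge1/36$ on $[-1/6,1/6]$, we get $n^2p\ll nd(h(j)+\log n)$. This is the second alternative.

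Otherwise $\Lambda_v\ge0$ at all finite places. Choose an infinite place $v$ where $|j|_v$ is maximal, and choose $n\ge p/576$ multiples of $P$ whose differences satisfy (iii). Then $n\ll d\log n$, which gives the first alternative.
\end{proof}

\subsection{Green Functions}

Let $N$ be a large multiple of $4$. We write $\Gamma=\Gamma_0(N)$ and $X_N=X_0(N)$. Let $J$ be the Jacobian of $X_N$, let $g_N$ be its genus, $\nu$ the number of cusps, and $\psi$ the degree of $j:X_N\to{\bf P}^1$. There are no elliptic points, and
\[
N\le\psi\ll N^{1+\epsilon},\qquad \nu\ll N^{1/2+\epsilon},\qquad 2g_N=\psi/6-\nu+2.
\]

For a place $v$ of $\IQ$ we use potential theory on the complex or Berkovich analytification of $X_N$ over $\IC_v$; see \cite{Zhang,Thuillier}. We normalize $dd^c\log|f|_v$ to be the divisor of $f$. Let $\mu_v$ be $1/\psi$ times the pull-back under $j$ of the following measure: the Dirac mass at the Gauss point if $v$ is finite, and the uniform probability measure on $|j-3|=1$ if $v=\infty$. Let $G_v(x,y)$ be the symmetric Green function with
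\[
dd^cG_v(x,\cdot)=\mu_v-\delta_x\quad\text{and}\quad\int G_v(x,\cdot)\,d\mu_v=0.
\]
We extend it bilinearly to divisors. Comparing Laplacians and mean values shows
\begin{equation}\label{eq:fiber}
G_v(x,j^*b)=-\log|j(x)-b|_v+\log^+|j(x)-3|_v+\log^+|b-3|_v
\end{equation}
and $G_v(x,j^*\infty)=\log^+|j(x)-3|_v$.

\begin{lemma}\label{lem:green}
There are $c_v\ge0$, with $c_p=0$ for $p\nmid N$, such that $G_v\ge-c_v$ and $\sum_vc_v\ll(\log N)^2$.
\end{lemma}

\begin{proof}
Fix $x\in X_N(\IC_v)$ and set $u=G_v(x,\cdot)$. This function is superharmonic off the support of $\mu_v$, so it attains its minimum $-m\le0$ on this support. If $v=p\nmid N$, the support is a single point and $m=0$. In general, the Dirichlet energy of $f=\min\{u,0\}$ satisfies
\begin{equation}\label{eq:energy}
\mathcal D(f)=-\int f\,dd^cu=-\int f\,d\mu_v\le m.
\end{equation}

Say $v=p$ and $p^k\|N$ with $k\ge1$. As $u$ has mean zero, $f$ takes both values $-m$ and $0$ on the support of $\mu_p$. Pick $\ell\in\{3,5\}$ different from $p$ and pull $f$ back to the modular curve of $\Gamma\cap\Gamma(\ell p^k)$. This multiplies the energy by the degree of the cover, which is $O(p^k\varphi(p^k))$. By Katz and Mazur \cite[Chapters 5 and 10, Theorem 13.7.6]{KM}, this curve has a regular model over $W(\overline{\bf F}_p)[\zeta_{p^k}]$ that is finite over the $j$-line. Its special fiber is reduced and has $n=p^k+p^{k-1}$ components $C_a$, any two of which meet. They correspond to the points above the Gauss point. Let $f_a$ be the values of $f$ at these points. Among all functions with these values, the one attached to a vertical $\IR$-divisor is harmonic elsewhere and so has the least energy. This least energy is
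\[
\frac{\varphi(p^k)}{\log p}\sum_{a<b}(C_a\cdot C_b)(f_a-f_b)^2\ge\frac{\varphi(p^k)}{\log p}\cdot\frac{nm^2}2 .
\]
So $m^2\ll\mathcal D(f)\log p$, and (\ref{eq:energy}) gives $m\ll\log p$.

Now say $v=\infty$. The set $|j-3|<2$ is a disjoint union of $\psi$ discs on which $j$ is a coordinate. On each of them $u+m+\psi^{-1}(\log2-\log^+|j-3|)$ is non-negative and superharmonic. By the weak Harnack inequality, its mean over the circle $|j-3|=1$ is at most an absolute constant $c\ge1$ times its minimum there. So $f+m$ has mean $O(1)$ on a circle where $u$ attains $-m$. On some circle $u$ has non-negative mean, and there $f+m\ge m/c-1$.

The circles are the images of $\gamma\mathcal C$, where $\mathcal C$ is a fixed curve in the upper half plane and $\gamma\in\Gamma\backslash\SL_2(\IZ)$. Let $\gamma_0$ be one of a fixed finite set of generators of $\SL_2(\IZ)$. The Poincar\'e and trace inequalities on a fixed domain containing $\mathcal C\cup\gamma_0\mathcal C$ show that the means of $f$ over $\gamma\mathcal C$ and $\gamma\gamma_0\mathcal C$ differ by $O(\mathcal D(f)^{1/2})$. The Schreier graphs of $\Gamma\backslash\SL_2(\IZ)$ are expanders by Selberg's theorem \cite[Section 4.4]{Lubotzky}, so they have diameter $O(\log N)$. Thus $m\ll1+m^{1/2}\log N$, and $m\ll(\log N)^2$.
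\end{proof}

\subsection{The N\'eron-Tate Pairing}

We send a divisor $D$, or its line bundle, to the class of $D-(\deg D)\infty$ in $J(\IQbar)\otimes\IR$. All cusps map to zero by the Manin-Drinfeld Theorem. For $x\in X_N(\IQbar)$ put $h(x)=h(j(x)-3)$, with $h(x)=0$ at the cusps. For distinct points $x,y$ over a number field $K$ put
\[
i(x,y)=\frac1{[K:\IQ]}\sum_v\ \sum_{\sigma:K\to\IC_v}G_v(\sigma x,\sigma y).
\]
We normalize the N\'eron-Tate pairing so that $\pair D{D'}=-i(D,D')$ for disjoint divisors of degree zero. This is possible by the theorem of Faltings and Hriljac.

The fibers of $j$ have class zero. Subtract $\psi^{-1}j^*b$ from $x$ and $\psi^{-1}j^*b'$ from $y$, where $b-3$ and $b'-3$ are suitable roots of unity. Then (\ref{eq:fiber}), the product formula, and Lemma \ref{lem:green} give
\begin{equation}\label{eq:mumford}
\pair xy=\frac{h(x)+h(y)}\psi-i(x,y)\le\frac{h(x)+h(y)}\psi+O((\log N)^2)\qquad(x\ne y).
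\end{equation}

\begin{lemma}\label{lem:self}
If $x$ is not a cusp, then $\pair xx\ge 2g_Nh(x)/\psi-O(N^{1+\epsilon})$.
\end{lemma}

\begin{proof}
The natural map $\pi:X_N\to X_0(4)\cong{\bf P}^1$ has degree $\psi/6$ and ramifies only at cusps. Let $F$ be the sum of all cusps and of all points of $\pi^{-1}(\pi(x))$ other than $x$. Its class is $-x$.

On both curves we surround each cusp, of width $\kappa$ say, by an open unit disc with coordinate $z$. At finite places we take $z=q^{1/\kappa}$, where $q$ is the Tate parameter. At infinity we take $z=(e^{4\pi}q)^{1/\kappa}$. These discs are disjoint, and on $X_N$ they avoid the support of $\mu_v$. Define $\ell_v$ on $X_0(4)$ to be $-\log|z|_v$ in the discs and $0$ elsewhere. This is a Weil function for the sum of the three cusps. As $j$ has degree $6$ on $X_0(4)$, the associated height of $\pi(x)$ is $h(x)/2+O(1)$.

Suppose $x$ lies in one of the discs at $v$, on which $\pi$ is $z\mapsto z^e$. The function $G_v(x,\cdot)+c_v$ is non-negative, so it dominates the Green function of the disc. The disc contains $e$ points $y$ of $F$, and all satisfy $|z(y)|_v\le|z(x)|_v$. For these,
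\[
G_v(x,y)\ge-\log|z(x)|_v-c'_v,
\]
where $c'_\infty=c_\infty+\log2$ and $c'_v=c_v$ otherwise. Hence $G_v(x,F)\ge\ell_v(\pi(x))-c'_v\deg F$, and this also holds if $x$ lies in none of the discs. Summing gives $i(x,F)\ge h(x)/2-O(N^{1+\epsilon})$. By the equality in (\ref{eq:mumford}),
\[
\pair xx=-\pair xF=i(x,F)-\frac{2(\psi/6-1)+\nu}\psi\,h(x),
\]
and the lemma follows.
\end{proof}

Let $T$ be a Rosati symmetric endomorphism of $J$ over $\IQ$. The quadratic form $\pair{T\,\cdot}{\cdot}$ is the canonical height of a symmetric line bundle on $J$. Let $\cM_T$ be its pull-back under $x\mapsto x-\infty$. If $T$ is induced by a symmetric correspondence $R$ and $\Delta$ is the diagonal, then $\cM_T$ is the class of $2R(\infty)-\Delta^*R$. In particular, $\cM_1$ is the canonical class plus $2\infty$. It has degree $2g_N$ and is represented by a cuspidal divisor.

\begin{lemma}\label{lem:quadratic}
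If the eigenvalues of $T$ lie in $[-r,r]$ with $r\in\IZ$, then
\[
\pair{Tx}x=\frac{\deg\cM_T}\psi\,h(x)-\pair{\cM_T}x+O(rN^{1+\epsilon})
\]
for all $x$. In particular, $\pair xx=2g_Nh(x)/\psi+O(N^{1+\epsilon})$.
\end{lemma}

\begin{proof}
Let $\mu_{T,v}$ be the curvature of $\cM_T$ with the pulled back canonical metric. It is linear in $T$ and non-negative if $T$ is positive semi-definite. So $|\mu_{T,v}|\le r\mu_{1,v}$. For $x\in X_N(K)$ set
\[
U_T(x)=\frac1{[K:\IQ]}\sum_v\sum_{\sigma:K\to\IC_v}\int(G_v(\sigma x,\cdot)+c_v)\,d\mu_{T,v}.
\]
The integrands are non-negative, so $|U_T|\le rU_1$.

Let $s$ be a rational section of $\cM_T$ whose divisor $D$ avoids $x$ and the cusps. The functions $-\log\|s\|_v$ and $G_v(\cdot,D)-\int G_v(\cdot,y)\,d\mu_{T,v}(y)$ have the same Laplacian, so they differ by a constant. We sum over all places, use (\ref{eq:mumford}), and determine the total constant by evaluating at any cusp $x_0$. The result is
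\begin{equation}\label{eq:exact}
\pair{Tx}x=\frac{\deg\cM_T}\psi\,h(x)-\pair{\cM_T}x-U_T(x)+U_T(x_0).
\end{equation}
It remains to show $U_1\ll N^{1+\epsilon}$. By Lemma \ref{lem:self} and (\ref{eq:exact}) with $T=1$, it suffices to do so at the cusps. There $U_1$ takes a single value, again by (\ref{eq:exact}). Averaging over the divisor $j^*\infty$ shows that this value is
\[
\frac1\psi\sum_v\int\log^+|j-3|_v\,d\mu_{1,v}+2g_N\sum_vc_v.
\]

If $v$ is finite, then $\mu_{1,v}$ is supported on the skeleton and gives no mass to open discs \cite{Zhang,Gubler}. So the integral vanishes. At infinity, $\mu_{1,\infty}$ is twice the sum of the area forms $|f|^2$ over an orthonormal basis of weight $2$ cusp forms. At a cusp of width $\kappa\le N$, the Fourier expansion shows that the integral of $({\rm Im}\,\tau)|f|^2$ over ${\rm Im}\,\tau>2$ is at most $2+\kappa/(4\pi)$ times that of $|f|^2$. So the archimedean integral is $O(g_NN)$.
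\end{proof}

\subsection{Hecke Correspondences}

Let $L$ be the ring of integral $2\times2$ matrices whose lower left entry is divisible by $N$, and let $L_n$ be the set of its elements of determinant $n\ge1$. Define
\[
R_n(\tau)=\sum_{\gamma\in\Gamma\backslash L_n}\gamma\tau .
\]
In modular terms, $R_n(E,C)$ is the sum of the pairs $(E',C')$ over all isomorphism classes of isogenies $E'\to E$ of degree $n$ that map $C'$ into $C$. So $R_n$ is defined over $\IQ$. As $L$ is stable under taking adjugates, the dual isogeny maps $C$ into $C'$, and $R_n$ is symmetric. Its eigenvalues on $J$ are at most $\deg R_n$ in modulus. The matrix $w=\left(\begin{smallmatrix}0&-1\\N&0\end{smallmatrix}\right)$ normalizes $L$. So the involution $w(E,C)=(E/C,E[N]/C)$ commutes with $R_n$.

Uniformly in $N$ we have
\begin{equation}\label{eq:deg}
\deg R_n\ll n^{1+\epsilon}.
\end{equation}
Indeed, the degree is a product of local coset counts. Give $L\otimes\IZ_p$ additive measure $1$. The elements with determinant divisible by $p^m$ have measure at most $(m+1)p^{-m}$. A coset of the unit group with determinant of valuation $m$ has measure at least $p^{-2m}/4$. So the local count is at most $4(m+1)p^m$.

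For $t>0$ set $\Theta(t)=\sum_{n\ge1}e^{-2\pi nt}R_n\in{\rm End}(J)\otimes\IR$. The next lemma is a case of the functional equation of Godement and Jacquet \cite{GJ}. We include the computation because the sign matters.

\begin{lemma}\label{lem:theta}
We have $\Theta(t)=-\dfrac1{Nt^2}\,w\,\Theta\Big(\dfrac1{Nt}\Big)$.
\end{lemma}

\begin{proof}
It is enough to check this on a cusp form $f$ of weight $2$. Put $\phi(u)=(f|u)(i)$ for $u\in\SL_2(\IR)$. For a real matrix $x=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ put
\[
\alpha(x)=\tfrac12(a+d+i(b-c))\quad\text{and}\quad\Phi(x)=\alpha(x)^2e^{-\pi(a^2+b^2+c^2+d^2)}.
\]
For $u_0\in\SL_2(\IR)$ consider
\[
I(u_0,t)=\int_{\Gamma\backslash\SL_2(\IR)}\phi(u)\sum_{\gamma\in L}\Phi(\sqrt t\,u^{-1}\gamma u_0)\,du .
\]
This converges absolutely as $\phi$ decays rapidly. We unfold along the $\Gamma$-orbits in $L$. The zero matrix contributes nothing. Nor do the matrices of rank one, because their stabilizers are unipotent and $f$ is cuspidal.

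Let $k_\theta$ be the rotation with $\alpha(k_\theta)=e^{i\theta}$. Expand $f|u_1$ in the functions $(\tau-i)^m/(\tau+i)^{m+2}$. This shows that $\phi(u_1k_\theta u)$ involves only the frequencies $e^{i(2m+2)\theta}$ with $m\ge0$, and that the coefficient of $e^{2i\theta}$ is $\phi(u_1)\alpha(u^{-1})^{-2}$. An orbit of negative determinant picks out the frequency $e^{-2i\theta}$, so it contributes zero. The orbit of $\gamma\in L_n$ contributes a fixed positive constant times
\[
(f|\gamma u_0)(i)\int_0^\infty nt\,e^{-2\pi nt\cosh r}\sinh r\,dr=\frac{e^{-2\pi nt}}{2\pi}(f|\gamma u_0)(i).
\]
Thus $I(u_0,t)$ is a fixed non-zero multiple of $(f|\Theta(t)|u_0)(i)$.

Now apply Poisson summation for the bilinear form ${\rm tr}(x\,{\rm adj}(y))$, which is invariant under $\SL_2(\IR)$ on both sides. The polynomial $\alpha^2$ is harmonic of degree $2$, and the Fourier transform of $\Phi$ is $-\Phi$. The lattice $L$ has covolume $N$ and dual $N^{-1}Lw$. Hence
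\[
I(u_0,t)=-N^{-1}t^{-2}I\big(N^{-1/2}wu_0,1/(Nt)\big).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:kill}
If $D\in J(\IQ)\otimes\IR$ and $Y>0$, then
\[
\sum_{n\ge1}\frac{e^{-2\pi n/Y}}nR_nD=\sum_{n\ge1}\frac{e^{-2\pi nY/N}}n\,wR_nD .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:theta}, $\Lambda(s)=\int_0^\infty\Theta(t)t^{s-1}dt$ is entire. For large ${\rm Re}\,s$ it equals a gamma factor times $\sum_nR_nn^{-s}$. This Dirichlet series is the zeta integral of the characteristic function of $L\otimes\widehat\IZ$. So on the isotypic part of a newform $f$ of level dividing $N$, it is $L(f,s)$ times an entire function \cite[Theorem 3.3]{GJ}.

If $L(f,1)\ne0$, the abelian variety attached to $f$ has only finitely many rational points \cite{KL}, \cite[Corollary 14.3]{Kato}. Therefore $\Lambda(1)$ vanishes on every isotypic factor of $J$ of positive rank, and $\Lambda(1)D=0$. Now split the integral at $t=1/Y$ and apply Lemma \ref{lem:theta} to the lower part.
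\end{proof}

An isogeny of degree $n$ changes the height of the $j$-invariant by $O(\log(2n))$; see \cite{Pazuki}. Suppose $h(x)\ge N^{3/2}$. Let $y\ne x$ be a point whose elliptic curve is linked to a conjugate of that of $x$ by an isogeny of degree at most $nN^2$. Then (\ref{eq:mumford}) gives the one-sided bound
\begin{equation}\label{eq:upper}
\pair xy\le O\big(N^{-1}h(x)\log(2n)\big).
\end{equation}

\begin{lemma}\label{lem:near}
Let $x$ be neither a cusp nor a CM point, and suppose $h(x)\ge N^{3/2}$. If $m\le N$ and $y\ne x$ occurs in $R_mx$, then $\pair xy\ge-O(m^3N^{-1/4+\epsilon}h(x))$.
\end{lemma}

\begin{proof}
Let $R$ be $R_m$, with the diagonal removed if $m$ is a square. We estimate its divisor of fixed points $\Delta^*R$.

At a fixed cusp, a branch of $R$ has the form $z\mapsto(z^a,\xi z^b)$ with $\xi$ a root of unity. It meets the diagonal with multiplicity at most $a$. So the cuspidal part of $\Delta^*R$ has degree at most $\nu\deg R_m$.

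The other intersections are transversal on each branch. They correspond to triples $(E,\alpha,C)$, where $\alpha$ is a non-scalar endomorphism of degree $m$ and $C$ is stable under $\alpha$. There are $O(m^2)$ pairs $(E,\alpha)$. For each, the possible $C$ are the zeros in ${\bf P}^1(\IZ/N\IZ)$ of a binary quadratic form whose discriminant is non-zero and at most $4m$ in modulus. There are $O(mN^\epsilon)$ such zeros. Every fixed point $z$ of this kind is a CM point with $h(z)\ll m$, so $\pair zz\ll N^{1+\epsilon}$ by Lemma \ref{lem:quadratic}.

It follows that $\deg\cM_R$ and $\pair{\cM_R}{\cM_R}^{1/2}$ are both $O(m^3N^{1/2+\epsilon})$. Also $\pair xx\ll h(x)$. Lemma \ref{lem:quadratic} and the Cauchy-Schwarz inequality now give $\pair{Rx}x=O(m^3N^{-1/4+\epsilon}h(x))$. The point $x$ does not occur in $Rx$ as it is not a CM point. We conclude by applying (\ref{eq:upper}) to the points of $Rx-y$.
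\end{proof}

\subsection{Proof of Proposition \ref{prop:degree}}

It is enough to treat $k=\IQ$. Indeed, $k$ is finite over some $\IQ(t_1,\dots,t_r)$. Specializing the $t_i$ at a general rational point preserves the order of the torsion point and leads to a number field of degree at most $[K:\IQ(t_1,\dots,t_r)]$.

Suppose the proposition fails for $\IQ$. Then there is a sequence of curves $E/K$ with points of order $N_0\to\infty$ and with $d=[K:\IQ]=N_0^{o(1)}$. We discard finitely many terms whenever convenient. By the bound for integral $j$-invariants, $E$ has no complex multiplication.

There is a divisor $M\ge N_0^{1/4}$ of $N_0$ with $h(j(E))\ge M^{2-o(1)}$. If $N_0$ has a prime factor of size at least $N_0^{1/4}$, we take it as $M$ and use Lemma \ref{lem:gap}. Otherwise $N_0$ has a divisor $M$ in $[N_0^{1/4},N_0^{1/2}]$, and we use (\ref{eq:david}). After an extension of degree at most $16$, the curve has a $K$-rational point of order $N=4M$. This point generates a subgroup $C$. Put $x=(E,C)\in X_N(K)$ and $h=h(x)$. Then
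\[
d=N^{o(1)},\qquad h\ge N^{3/2},\qquad\pair xx=(1/6+o(1))h,
\]
the last by Lemma \ref{lem:quadratic}. Let $x_a=(E_a,C_a)$ be the distinct conjugates of $x$, and let $D$ be their sum.

\smallskip
\emph{Step 1. If $x_b$ occurs in $wR_nx_a$, then $n\ge N^{1-o(1)}$.}

There is an isogeny $E_a\to E_b$ of degree $nN$ that kills $C_a$ and maps $E_a[N]$ into $C_b$. As there is no complex multiplication, this isogeny and all points of $C_a$ and $C_b$ are defined over a field $K'$ of degree at most $2d^2$. The image of $E_a[N]$, of order $r$ say, has trivial Galois action. By the Weil pairing it is a quotient of $E_a[N]/C_a\cong\mu_N$. So $\mu_r\subset K'$ and $r=N^{o(1)}$. The kernel of the isogeny has at least $N^2/r$ elements, hence $n\ge N/r$.

\smallskip
\emph{Step 2. If $n\le N^{1/50}$ and $y\ne x_b$ occurs in $R_nx_a$, then}
\begin{equation}\label{eq:lower}
\pair y{x_b}\ge-O(N^{-1/28+\epsilon}h).
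\end{equation}

Let $m_0\le\infty$ be the least $m$ such that $x_b$ occurs in $R_my$. If $m_0\le N^{1/14}$, then (\ref{eq:lower}) follows from Lemma \ref{lem:near} and the symmetry of $R_{m_0}$. Suppose $m_0>N^{1/14}$. Lemma \ref{lem:theta} at $t=N^{-1/2}$ gives
\[
\sum_{m\ge1}e^{-2\pi m/\sqrt N}\pair{R_my+wR_my}{x_b}=0.
\]
All weights are positive. We sort the points of $R_my+wR_my$ into three groups.

First, the scalar matrices contribute $y$, with total weight $\sum_{l\ge1}e^{-2\pi l^2/\sqrt N}\gg N^{1/4}$.

Second, consider the occurrences of $x_b$. If $m_0$ is finite, the homomorphisms between the two elliptic curves that respect the level structures form an infinite cyclic group. So $x_b$ occurs once in each $R_{m_0l^2}y$ and in no other $R_my$. The total weight of these terms is at most $N^{1/4}m_0^{-1/2}$. If $x_b$ occurs in $wR_my$, it occurs in $wR_{mn}x_a$ because $L$ is a ring. Then $m\ge N^{9/10}$ by Step 1, so these terms have total weight $O(1)$.

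Third, all remaining points differ from $x_b$. By (\ref{eq:deg}) and (\ref{eq:upper}) they contribute at most $O(N^\epsilon h)$.

Altogether $\pair y{x_b}\ge-O((m_0^{-1/2}+N^{-1/4+\epsilon})h)$, which implies (\ref{eq:lower}).

\smallskip
\emph{Step 3. The contradiction.}

We apply Lemma \ref{lem:kill} with $Y=N^{1/100}$ and pair both sides with $D$.

On the left, the terms with $n>N^{1/50}$ add up to $o(h)$, since $|\pair{R_nD}D|\le d^2\pair xx\deg R_n$. We expand the other terms into pairings $\pair y{x_b}$. Those with $y=x_b$ are positive, and $n=1$ supplies at least $(1/6+o(1))h$. By (\ref{eq:deg}) and (\ref{eq:lower}), those with $y\ne x_b$ add up to at least $-O(d^2N^{1/50-1/28+\epsilon}h)$. So the left side is at least $(1/6+o(1))h$.

We expand the right side in the same way. By Step 1, pairings with $y=x_b$ occur only for $n\ge N^{1-o(1)}$, and the factor $e^{-2\pi nY/N}$ makes their total $o(h)$. By (\ref{eq:deg}) and (\ref{eq:upper}), the others add up to at most
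\[
O\Big(\frac{d^2h}N\sum_{n\ge1}n^\epsilon e^{-2\pi nY/N}\Big)=O(d^2N^{\epsilon}Y^{-1}h).
\]
So the right side is at most $o(h)$, a contradiction. \qed

\section{The Rank of the Betti Map}\label{sec:betti}

Let $S$ be smooth and irreducible and let $\cA\to S$ be an abelian scheme of relative dimension $g$. Its universal vector extension $\cA^\natural$ has relative dimension $2g$ and fibers
\[
\cA^\natural_s(\IC)=H_1(\cA_s,\IC)/H_1(\cA_s,\IZ).
\]
We refer to \cite{MM,BP} for its basic properties. The maximal compact subgroup $H_1(\cA_s,\IR)/H_1(\cA_s,\IZ)$ maps bijectively to $\cA_s(\IC)$.

Let $\sigma$ be a section of $\cA^\natural$ and $\bar\sigma$ its image in $\cA$. The coordinates of a logarithm of $\sigma$ in a local basis of the integral homology define the Betti map $\beta$. It is a multivalued holomorphic map to $\IC^{2g}$, and $\sigma(s)$ is torsion exactly when $\beta(s)\in\IQ^{2g}$. The differential $d\beta$ expresses the Gauss-Manin derivative of $\log\sigma$, which is an algebraic section of ${\rm Lie}\,\cA^\natural\otimes\Omega^1_S$. So $d\beta$ attains its maximal rank on a Zariski open set.

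\begin{proposition}\label{prop:rank}
Suppose that the geometric generic fiber of $\cA$ is isogenous to a product of elliptic curves and that $\bar\sigma$ lies in none of its proper algebraic subgroups. If $\sigma(s)$ is torsion for a Zariski dense set of $s\in S$, then $\beta$ has generic rank $2g$.
\end{proposition}

Hypotheses and conclusion are unaffected by isogenies and by dominant \'etale base change. So we may assume the following. The variety $S$ is affine, and $\cA$ is a product of elliptic schemes $\cE_1,\dots,\cE_g$ in Weierstrass form. Every abelian subvariety of the geometric generic fiber extends to an abelian subscheme. No component of $\bar\sigma$ meets the zero section. Finally, $d\beta$ has constant rank.

\subsection{A Definable Set}

Definable will mean definable in the o-minimal structure $\IR_{\rm an,exp}$. It admits analytic cell decomposition \cite{DM}.

Let $\omega_1,\omega_2$ be a period basis of an elliptic curve, with quasi-periods $\eta_1,\eta_2$. The universal vector extension is the quotient of $\IC^2$ by the group generated by $(\omega_1,\eta_1)$ and $(\omega_2,\eta_2)$. Away from the fiber above zero, the point $(z,u)$ has algebraic coordinates
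\begin{equation}\label{eq:coords}
(\wp(z),\ \wp'(z),\ \zeta(z)-u).
\end{equation}

Let $\widetilde S$ be the set of tuples consisting of a point $s\in S$, an oriented period basis of each $\cE_{i,s}$, and a value of the Betti map at $s$ in these bases. It is a complex submanifold of $S\times\IC^{4g}$ and a covering space of $S$. We regard $\beta$ as a single-valued map on $\widetilde S$. Let $\cF\subset\widetilde S$ be the subset where all period ratios lie in the standard fundamental domain and where $\beta\in[0,1)^{2g}$.

The functions $\wp$, $\wp'$, $\zeta$, the quasi-periods, and the Weierstrass invariants can be expressed through theta functions and their derivatives. So $\cF$ is definable by Peterzil and Starchenko \cite{PS}. If $\sigma(s)$ has order $N$, then $s$ has a preimage in $\cF$, and $\beta$ maps it to a rational point of height at most $N$.

For a subspace $W\subset\IQ^{2g}$, let $F_W\subset\widetilde S$ be the set of points at which
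\begin{enumerate}
\item[(i)] $W$ is the rational homology of an abelian subvariety of the fiber, and
\item[(ii)] the image of $d\beta$ contains $W_\IC$.
\end{enumerate}
As $d\beta$ has constant rank, $F_W$ is a closed analytic subset.

\subsection{Semi-algebraic Arcs}

We use the Ax-Schanuel Theorem in the following form.

\begin{theorem}[Bakker-Tsimerman {\cite[Theorem 1.1]{BT}}]\label{thm:AS}
Consider an admissible graded-polarizable variation of integral mixed Hodge structures on a smooth irreducible variety $Y$, with connected algebraic monodromy group $G$. Let $\mathcal L$ be a leaf of flat frames of the associated algebraic vector bundle. Its Zariski closure $P$ is a principal $G$-bundle over $Y$. Let $P'\subset P$ be an irreducible closed subvariety and $U$ an irreducible analytic component of $P'\cap\mathcal L$. If the image of $U$ in $Y$ is Zariski dense, then
\[
\dim P'\ge\dim U+\dim G.
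\]
\end{theorem}

\begin{lemma}\label{lem:arc}
Let $\gamma:(0,1)\to\widetilde S$ be real analytic. Suppose that $\beta\circ\gamma$ is non-constant and takes values in a semi-algebraic curve in $\IR^{2g}$. Then $\gamma$ lies in $F_W$ for some $W\ne0$.
\end{lemma}

\begin{proof}
By analytic continuation we may pass to subarcs. Let $Y$ be the Zariski closure of the image of $\gamma$ in $S$; it is irreducible. We replace $Y$ by a smooth open subset on which $\beta|_Y$ has constant rank $r$. We will also pass freely to finite \'etale covers of $Y$.

Consider the variation attached to the one-motive $[\IZ\to\cA_Y]$ given by $\bar\sigma$. Its algebraic monodromy group $G$ may be assumed connected. It acts on the values of $\beta$ by affine transformations. The translations in $G$ are given by a subspace $W\subset\IQ^{2g}$. By Andr\'e's normality theorem \cite[Theorem 1]{Andre}, $W$ is the homology of an abelian subscheme $\cB\subset\cA_Y$. Let $\sigma'$ be the image of $\sigma$ in $(\cA_Y/\cB)^\natural$. The linear part of $G$ is semi-simple, so $G$ fixes a rational point modulo $W$. By the theorem of the fixed part, some positive multiple $m\bar\sigma'$ is then a constant section of a constant abelian subscheme of $\cA_Y/\cB$. This is Manin's theorem of the kernel; see \cite{Andre,BP}.

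Lift this constant to the maximal compact subgroup. We obtain an algebraic section $\sigma_0$ of $(\cA_Y/\cB)^\natural$ with real and locally constant Betti coordinates. The difference $m\sigma'-\sigma_0$ is an algebraic section of the vector part. Along $\gamma$ it also lies in the maximal compact subgroup, so it vanishes there. Hence it vanishes on $Y$. Thus $\beta|_Y$ takes values in a single coset $b_0+W_\IC$. In particular $W\ne0$, since $\beta\circ\gamma$ is not constant.

It remains to prove $r\ge\dim W$. The lift $\sigma$ of $\bar\sigma$ corresponds to an algebraic section of the de Rham realization of the one-motive, and its coordinates in a flat frame are $(\beta,1)$; see \cite[Section 10.1]{Deligne} and \cite{BP}. Let $\mathcal L$ be the leaf of this frame and let $P$ be as in Theorem \ref{thm:AS}. Taking the coordinates of the section in a frame defines a $G$-equivariant morphism $e:P\to b_0+W_\IC$ that restricts to $\beta$ on $\mathcal L$. As $W_\IC\subset G$ acts simply transitively on the target, $e$ is a trivial fibration.

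Let $C$ be the complex Zariski closure of the image of $\beta\circ\gamma$. It is an irreducible curve, so $P'=e^{-1}(C)$ is irreducible of dimension
\[
\dim Y+\dim G-\dim W+1 .
\]
Near a general point of $\gamma$, the map $\beta|_Y$ is a submersion onto a complex manifold of dimension $r$. This manifold contains an arc of $C$, and hence a germ of $C$. Therefore $P'\cap\mathcal L$ has a component $U$ of dimension at least $\dim Y-r+1$ that contains a lift of a subarc of $\gamma$. Its image in $Y$ is Zariski dense. Theorem \ref{thm:AS} now gives $r\ge\dim W$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:rank}}

We use induction on $g$, the case $g=0$ being trivial. Suppose that $g\ge1$ and that the rank of $\beta$ is less than $2g$.

By definable triviality \cite[Chapter 9]{vdD}, we can partition $\beta(\cF)$ into finitely many definable sets over which $\beta|_\cF$ is definably trivial. To each we apply the Pila-Wilkie Theorem in Pila's form \cite[Theorem 3.6]{Pila}, with exponent $\delta/(2g)$ and with $\delta$ from Proposition \ref{prop:degree}. It provides finitely many definable families of subsets, called blocks, such that the rational points of height at most $N$ lie in $O(N^{\delta/(2g)})$ blocks. A block is either a single point, or it contains a non-constant semi-algebraic arc starting at any of its points.

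Let $\Omega\subset\cF$ be the preimage of the union of all blocks of the second kind. It is definable. By triviality, each point of $\Omega$ is the starting point of a definable arc in $\cF$ that lifts a semi-algebraic arc. Such an arc is analytic on an initial open interval. As the sets $F_W$ are closed, Lemma \ref{lem:arc} gives $\Omega\subset\bigcup_{W\ne0}F_W$. Decompose $\Omega$ into finitely many analytic cells. By Baire's Theorem and analytic continuation, each cell lies in a single $F_W$. So finitely many $W$ suffice.

Fix one of these $W$. The abelian subvarieties in condition (i) have a degree that depends only on $W$, so they form a bounded family over $S$. Outside a proper closed subset of $S$, each of them is therefore a fiber of one of finitely many non-zero abelian subschemes $\cB\subset\cA$. The induction hypothesis applies to the image of $\sigma$ in $(\cA/\cB)^\natural$. So outside a further proper closed subset, $d\beta$ is surjective modulo $H_1(\cB,\IC)$. At a point of $F_W$ lying over neither subset, condition (ii) would make $d\beta$ surjective, contrary to our assumption. We conclude that $\Omega$ lies over a proper closed subset $Z\subset S$.

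Embed $S$ in an affine space. Choose a finitely generated field $k$ over which this embedding, $\cE_1,\dots,\cE_g$, $\sigma$, and $Z$ are defined. Let $S_N$ be the set of $s\in S\smallsetminus Z$ for which $\sigma(s)$ has order exactly $N$. It is locally closed and defined over $k$. As $\sigma$ is not a torsion section, our density hypothesis shows that $S_N\ne\emptyset$ for infinitely many $N$. Take such an $N$, and an affine subspace $H$ defined over $\IQ$ for which $H\cap S_N$ is finite and non-empty. The implied constants below do not depend on $N$ or $H$.

If $s\in H\cap S_N$, then some component of $\bar\sigma(s)$ has order at least $N^{1/g}$. The set $H\cap S_N$ is stable under conjugation over $k$, so Proposition \ref{prop:degree} gives $\#(H\cap S_N)\gg N^{\delta/g}$. Lift these points to $\cF$. For a rational vector $b$ of order $N$ modulo $\IZ^{2g}$, the points of $H\cap(S\smallsetminus Z)$ that have a lift to $\cF$ with $\beta=b$ form a finite set. These sets belong to a single definable family, with parameters $b$ and $H$, so their cardinality is bounded. Hence $\beta$ takes $\gg N^{\delta/g}$ distinct rational values of height at most $N$ on our lifts.

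For large $N$, two of these values lie in the same block. Then the corresponding lifts lie in $\Omega$, although they do not lie over $Z$. This contradiction completes the proof. \qed

\section{Proof of the Main Result}\label{sec:proof}

We keep the notation of Theorem \ref{thm:main}. Let $g$ and $n$ be the relative dimensions of $\cA$ and $\cG$. We may shrink $S$. The universal property gives a homomorphism $\rho:\cA^\natural\to\cG$ over $\cA$, and we may assume that it has constant rank on the vector parts.

Vector groups are uniquely divisible. So the torsion points of $\cA^\natural$ and those of $\cG$ both correspond bijectively to those of $\cA$. Hence every torsion point of $\cG$ is the image of a torsion point of $\cA^\natural$. By density, $X$ lies in the closed subgroup scheme $\rho(\cA^\natural)$. The hypothesis on $X$ then forces $\rho$ to be surjective, and its fibers have dimension $2g-n$.

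The Zariski closure of the set of torsion points in $\rho^{-1}(X)$ has an irreducible component that dominates $X$. Let $S'$ be the smooth locus of this component. Over $S'$, the pull-back of $\cA^\natural$ has a tautological section $\sigma$, which is torsion on a Zariski dense set. Algebraic subgroups of an abelian variety over an algebraically closed field are unchanged by extending the field. So if $\bar\sigma$ lay in a proper algebraic subgroup of the geometric generic fiber over $S'$, this subgroup would be defined over $\overline{\IC(S)}$. Its preimage in $\cG$ would contain a component of the geometric generic fiber of $X$, which we have excluded.

Proposition \ref{prop:rank} therefore applies. The Betti map is holomorphic, so
\[
2g\le\dim S'\le\dim X+2g-n .
\]
This proves Theorem \ref{thm:main}. \qed

\medskip
Finally, we prove Theorem \ref{thm:lame}. Suppose that $V\cap\Sigma^n$ is Zariski dense in $V$. Over a dense open $S\subset V$, choose Weierstrass families $\cE_1,\dots,\cE_n$ whose $j$-invariants are the coordinates. Let $\cA$ be their product. Consider the points of $\cA^\natural$ such that, in every factor, the projection to $\cE_i$ is not $2$-torsion and the last coordinate in (\ref{eq:coords}) vanishes. They form a subvariety of dimension $\dim V+n<2n$. It has a torsion point above every point of $S\cap\Sigma^n$.

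Take a component of the Zariski closure of these torsion points that dominates $S$, and let $\sigma$ be the tautological section over its smooth locus. By Proposition \ref{prop:rank}, $\bar\sigma$ lies in a proper algebraic subgroup. The generic fibers of the $\cE_i$ are pairwise non-isogenous, so some component of $\bar\sigma$ is a torsion section, of order $m>2$ say. The corresponding coordinate of $V$ is non-constant. So the finitely many forms $Z_{r,s}$ with $(r,s)$ of order $m$ modulo $\IZ^2$ have zeros with infinitely many different $j$-invariants. This is impossible for non-zero modular forms. \qed

\end{document}
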